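# Integral p-adic cohomology of open and singular varieties without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that differential forms, with or without logarithmic poles, satisfy cdh descent on smooth varieties in characteristic $p$, in all dimensions and cohomological degrees. We deduce an unconditional integral $p$-adic cohomology theory for all varieties over a perfect field. It satisfies cdh descent, agrees integrally with log crystalline cohomology, and agrees rationally with rigid cohomology. Its groups are finitely generated up to torsion of bounded exponent, so the rigid cohomology of every variety carries a functorial lattice. For proper varieties we also obtain a theory that is finitely generated, torsion included.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p$ and let $W=W(k)$. A *variety* is a separated $k$-scheme of finite type. An *nc pair* $(S,U)$ is a smooth variety $S$ with an open subset $U$ whose complement $D$ is a simple normal crossing divisor, possibly empty.

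Davis, Langer and Zink [DLZ] introduced overconvergent de Rham–Witt cohomology as an integral refinement of rigid cohomology. Lawless [La] extended their rational comparison theorem to all smooth varieties. However, Ertl and Shiho [ES] showed that the integral groups need not be finitely generated, even modulo torsion.

The underlying problem, as formulated by Ertl, Shiho and Sprang [ESS], is to find a $W$-linear cohomology theory of varieties that

- (i) is finitely generated;
- (ii) is log crystalline cohomology in the presence of a normal crossing compactification;
- (iii) is rationally rigid cohomology.

### Previous results

- [ESS] constructs such a theory assuming strong resolution, two forms of embedded resolution, and weak factorization. Unconditionally it treats degrees $\le1$. Merici [Me] weakened the hypotheses.
- Merici, Rülling and Saito [MRS] define tame de Rham–Witt cohomology. They prove (ii) for it under a form of resolution known in dimension $\le2$. For tame differential forms, Hübner [Hü] proved the comparison in degree $0$ unconditionally.
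- On smooth varieties, Annala, Hoyois and Iwasa [AHI] obtain a theory with (ii) and (iii) by $\mathbb A^1$-colocalization; see also Park [Pa]. Thus independence of the compactification is known.
- Geisser [Ge] proved $H^i_{\rm Zar}(X,\Omega^j)=H^i_{\rm cdh}(X,\Omega^j)$ for smooth $X$ assuming resolution. The case $i=0$ is due to Huber–Kelly [HK]. The analogue for the sheaves $\Omega^j_{\log}$ of dlog symbols is due to Elmanto–Morrow [EM].

Resolution in characteristic $p$ has been announced in recent preprints, for example arXiv:2608.20066. I have not verified these claims and do not use them.

### New results

For $U\subset S$ open, let $\underline\Omega^j(S,U)$ be the cdh cohomology of $S$ with coefficients in $j$-forms with logarithmic poles outside $U$, as defined in §4. For $U=S$ this is $R\Gamma_{\rm cdh}(S,\Omega^j)$.

**Theorem A.** For every nc pair and every $j$,
$$R\Gamma(S,\Omega^j_S(\log D))\simeq\underline\Omega^j(S,U).$$
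Moreover, for smooth $X$ and all $i,j,n$, one has $H^i_{\rm Zar}(X,W_n\Omega^j)=H^i_{\rm cdh}(X,W_n\Omega^j)$.

**Theorem B.** There is a contravariant functor $X\mapsto R\Gamma(X/W)$ from all varieties to derived $p$-complete $E_\infty$-$W$-algebras with Frobenius, with the following properties.

1. It satisfies cdh descent and is $\mathbb A^1$-invariant. Its cohomology lies in degrees $[0,2\dim X]$.
2. For a proper nc pair, $R\Gamma(U/W)\simeq R\Gamma_{\rm crys}((S,D)/W)$ functorially.
3. For every $X$, $H^i(X/W)[1/p]\cong H^i_{\rm rig}(X)$ functorially.
4. $H^i(X/W)$ is the direct sum of a finite free module and a module killed by a power of $p$. Hence $H^i(X/W)/\text{torsion}$ is a functorial Frobenius-stable lattice in $H^i_{\rm rig}(X)$.
5. $H^i(X/W)$ is finitely generated if $i\le2$ or $\dim X\le3$. It is finitely generated for all $i$ if local uniformization, in the form stated in §6, holds in dimension $\le\dim X$.

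**Theorem C.** On proper varieties, with arbitrary singularities, there is a subfunctor $G^i\subset H^i(-/W)$ satisfying (i), (ii) and (iii).

**What is not proved.** For $i\ge3$ and $\dim X\ge4$, I do not prove unconditionally that the bounded torsion in B(4) has finite length. Descent is not claimed for $G^i$.

### Method

We add one variable at a time. This reduces Theorem A to the affine line over an arbitrary valuation ring. Reductions of this kind occur in van der Put [vdP] and in [EM].

The difficulty is that wild ramification and defect make integral differential forms hard to control. We construct the required forms as traces $\operatorname{Tr}(a\,u^{-1}du)$, where $a$ and $u$ are commuting matrices. Their integrality then follows from Gaussian elimination, regardless of ramification.

## 2. Forms on valuation rings

All differentials are relative to $k$. Let $V\supset k$ be a valuation ring with fraction field $K$, and let $V\subset A\subset K$ be a localization. Put
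$$\Omega^j(V,A)=\sum_{a_i\in A^\times}V\cdot\operatorname{dlog}a_1\wedge\dots\wedge\operatorname{dlog}a_j\subset\Omega^j_K,\qquad \Omega_V^{j,+}=\Omega^j(V,K).$$
Set $\Omega^j(V,0)=0$. Since $dx=d(1+x)$, we have $dV\subset\Omega^1(V,V)$, so $\Omega^\bullet(V,A)$ is a complex.

We use three known facts.

- **(V1)** The cotangent complex $L_V$ is a flat module in degree $0$ [GR, §6.5]. Hence $\Omega^j(V,V)=\Omega^j_V$.
- **(V2)** The log differentials of $(V,V\setminus0)$ are torsion free [GR, §6.5], [Hü, §4.1].
- **(V3)** The inverse Cartier map $\Omega^j_V\to H^j(\Omega^\bullet_V)$ is bijective (Gabber, [KST, Appendix]).

For a prelog ring, $L$ denotes Gabber's cotangent complex [Ol, §8]. It is invariant under logification.

**Lemma 2.1.** $\bigwedge^jL_{(V,V\cap A^\times)}\simeq\Omega^j(V,A)$.

*Proof.* The positive cone of a totally ordered abelian group is a filtered union of finitely generated free monoids [GR, §6.1]. So $V\setminus0$ is a filtered union of monoids $M=V^\times x_1^{\mathbb N}\cdots x_r^{\mathbb N}\cong V^\times\times\mathbb N^r$. The cone of $L_V\to L_{(V,M)}$ is $\bigoplus_iV/x_i$.

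Replacing $M$ by $M\cap A^\times$ selects the direct summand indexed by the $x_i\in A^\times$. In the colimit, $L_{(V,V\cap A^\times)}$ is therefore discrete and injects into $L_{(V,V\setminus0)}$. By (V2) it is flat. Its exterior powers are then flat and inject into $\Omega^j_K$, with the stated image. ∎

For a prime $\mathfrak q\subset V$, put $N^j_{\mathfrak q}=\ker(\Omega^j_{V_{\mathfrak q}}\to\Omega^j_{\kappa(\mathfrak q)})$.

**Lemma 2.2.**

(a) If $A\subset V_{\mathfrak q}$, there is an exact sequence
$$0\to N^j_{\mathfrak q}\to\Omega^j(V,A)\to\Omega^j(V/\mathfrak q,A/\mathfrak q)\to0.$$

(b) If $\mathfrak q=\sqrt{\pi V}$ with $\pi\ne0$, then $N^j_{\mathfrak q}=\mathfrak q\,\Omega^j(V,V[1/\pi])$.

*Proof.* (a) For $s\in V\setminus\mathfrak q$, every element of $\mathfrak q$ has the form $s^2y$ with $y\in\mathfrak q$. So $\mathfrak q\Omega^j_V+d\mathfrak q\wedge\Omega_V^{j-1}$ is $s$-divisible, and equals its localization $N^j_{\mathfrak q}$. Thus $N^j_{\mathfrak q}\subset\Omega^j(V,A)\subset\Omega^j_{V_{\mathfrak q}}$. Surjectivity holds because units lift.

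(b) Let $x\in\mathfrak q$. If $x$ is a unit of $V[1/\pi]$, then $dx=x\operatorname{dlog}x$. Otherwise $x+\pi$ is such a unit and $dx=d(x+\pi)-d\pi$. This proves $\subset$.

For the converse, note that $G=V[1/\pi]^\times/V_{\mathfrak q}^\times$ is archimedean and that $N^\bullet_{\mathfrak q}$ is an ideal of $\Omega^\bullet_{V_{\mathfrak q}}$. Fix $x\in\mathfrak q$. It suffices to show that $x\operatorname{dlog}b_1\cdots\operatorname{dlog}b_m\in N^m_{\mathfrak q}$ for $1\le m\le j$, with the $b_i$ in some generating set of $G$.

If $G$ is cyclic, use a generator $\varpi$ of $\mathfrak qV_{\mathfrak q}$; then $x\operatorname{dlog}\varpi\in V_{\mathfrak q}\,d\varpi$. If $G$ is dense, it is generated by elements $b\in\mathfrak q$ with $x\in b^jV_{\mathfrak q}$. The form then lies in $V_{\mathfrak q}\,db_1\cdots db_m$. ∎

**Lemma 2.3.** The inverse Cartier map $\Omega^j(V,A)\to H^j(\Omega^\bullet(V,A))$ is bijective.

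*Proof.* The map exists by Lemma 2.1. By a limit argument we may assume that $V$ has finite rank, and we induct on the rank. Rank $0$ is classical.

Let $\mathfrak q$ be the prime of height one. The Cartier isomorphism holds for $N^\bullet_{\mathfrak q}$, by (V3) for $V_{\mathfrak q}$ and $\kappa(\mathfrak q)$. It remains to prove it for the quotient complex. If $A\ne K$, use Lemma 2.2(a) and induction.

If $A=K$, the quotient is $\Omega^{\bullet,+}_V/\mathfrak q$ by Lemma 2.2(b). By Lemma 2.1, $\Omega^{1,+}_V$ is the quotient of $V\otimes K^\times$ by the relations making $a\mapsto a\otimes a$ additive. Modulo $\mathfrak q$, these relations kill $1+\mathfrak q$ and impose the corresponding relations for $V/\mathfrak q$. Hence
$$\Omega^{\bullet,+}_V/\mathfrak q\cong\Omega^{\bullet,+}_{V/\mathfrak q}\otimes_{\mathbb F_p}\textstyle\bigwedge^\bullet(G/p),\qquad G=K^\times/V_{\mathfrak q}^\times .$$
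The second factor is spanned by dlog forms, which are closed and fixed by the inverse Cartier map. Induction finishes the proof. ∎

## 3. The affine line over a valuation ring

Let $V$ be henselian of finite positive rank, with height-one prime $\mathfrak q=\sqrt{\pi V}$. Put $E=K(t)$. Let $(\mathcal Y,\mathcal O)$ be the Riemann–Zariski space of valuation rings $B$ of $E$ that contain $V[t]$.

Fix $f\in\{1,t\}$ and $\mathfrak a\in\{V,\mathfrak q\}$. Put $\theta=dt/f$ and $\mathcal I=\sqrt{\mathfrak a\mathcal O}$. Let $\mathcal E^j$ be the subsheaf of the constant sheaf $\Omega^j_E$ with stalks $\Omega^j(B,B[1/\pi f])$.

Call a polynomial in $V[t]$ *primitive* if one of its coefficients is a unit. By McCoy's lemma, such a polynomial is a non-zero-divisor on $M[t]$ for every $V$-module $M$.

**Proposition 3.1.** $R\Gamma(\mathcal Y,\mathcal I\mathcal E^j)$ is concentrated in degree $0$, where it equals
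$$P^j_{\mathfrak a}=\mathfrak a\Omega_V^{j,+}[t]\ \oplus\ \mathfrak a\Omega_V^{j-1,+}[t]\wedge\theta .$$

*Proof.* **Step 0: cohomological dimension.** The space $\mathcal Y$ is the limit of the blow-ups $Y'$ of $Y=\mathbb A^1_V$ in finitely generated ideals containing a power of $\pi$. Indeed, two elements of $V[t]$ that are coprime in $K[t]$ generate such an ideal. Each $Y'$ is flat of finite type over $V$, hence finitely presented with fibres of dimension $\le1$.

Call an $\mathcal O$-module $\mathcal F$ *quasi-coherent* if $\mathcal F_{B'}=\mathcal F_B\otimes_BB'$ whenever $B\subset B'$. This class is closed under kernels, cokernels and sums, and it contains all sheaves used below. The direct images of such an $\mathcal F$ on the $Y'$ are quasi-coherent, and $H^i(\mathcal Y,\mathcal F)$ is the colimit of their cohomology groups. Since $Y'\to Y$ is proper with fibres of dimension $\le1$, we get $H^i(\mathcal Y,\mathcal F)=0$ for $i\ge2$.

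**Step 1: $H^1(\mathcal Y,\mathcal I)=0$.** Suppose first that $K$ is algebraically closed. Then $\mathcal I=\mathfrak a\mathcal O$ is a filtered colimit of copies of $\mathcal O$.

By [Te1, Theorem 1.5], semistable models are cofinal among models of $\mathbb P^1_K$. Their fibres are nodal curves of arithmetic genus $0$, and every closed subscheme of such a curve has $H^1(\mathcal O)=0$. By base change for top cohomology and Nakayama's lemma, the first higher direct image of $\mathcal O$ from such a model to $\mathbb P^1_V$ vanishes. Hence $H^1(\mathcal Y,\mathcal O)=0$.

For general $K$, we must show that every $\sigma\in H^0(\mathcal Y,E/\mathcal I)$ comes from $E$. After subtracting an element of $E$, we may assume that $\sigma$ vanishes on the open subset $\mathbb A^1_K$. Let $\bar V$ be the extension of $V$ to $\bar K$, and put $\bar{\mathfrak a}=\sqrt{\mathfrak a\bar V}$. By the first case, the pullback of $\sigma$ is represented by some $g\in\bar K(t)$. This function has no poles on $\mathbb A^1$, so $g\in\bar K[t]$.

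At the Gauss point, $\sigma$ is represented by $h/w$ with $h\in K[t]$ and $w$ primitive. Thus $gw-h\in\bar{\mathfrak a}[t]$. McCoy's lemma for $M=\bar K/(K+\bar{\mathfrak a})$ gives $g\in K[t]+\bar{\mathfrak a}[t]$, so we may take $g\in K[t]$. Pullback to $\bar K$ is injective on the stalks of $E/\mathcal I$. Therefore $\sigma=g$.

**Step 2: allowing all poles.** Let $\mathcal G^j$ be the sheaf with stalks $\Omega_B^{j,+}$. It is generated by the global sections $\operatorname{dlog}e_1\cdots\operatorname{dlog}e_j$ with $e_i\in E^\times$. So $\mathcal I\mathcal G^j$ is a quotient of a sum of copies of $\mathcal I$. Steps 0 and 1 give $H^1(\mathcal Y,\mathcal I\mathcal G^j)=0$.

**Step 3: residues.** Let $x$ be a closed point of $\operatorname{Spec}K[t,1/f]$. Write $\phi$ for its minimal polynomial, $(O_x,\mathfrak m_x)$ for its local ring and $L=K(x)$ for its residue field. Since $V$ is henselian, its integral closure $V_L$ in $L$ is a valuation ring. The map $B\mapsto\bar B=B/\mathfrak m_x$ identifies the closed set $\{B\subset O_x\}$ with the spectrum of the valuation ring $V_L[x]$.

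Let $\mathcal R_x$ be the sheaf on this closed set with stalks $\sqrt{\mathfrak a\bar B}\cdot\Omega^{j-1,+}_{\bar B}$. We claim that
$$0\to\mathcal I\mathcal E^j\to\mathcal I\mathcal G^j\xrightarrow{\rm Res}\bigoplus_x\mathcal R_x\to0$$
is exact.

The ring $B[1/\pi f]$ is either $E$, in which case there is nothing to check, or some $O_x$. In the second case, an element of the middle stalk is $\alpha+\operatorname{dlog}\phi\wedge\beta$ with $\alpha,\beta\in(\mathcal I\mathcal E)_B$. Its residue is $\beta|_x$, so Res is surjective. If $\beta|_x=0$, then $\beta\in\phi\,\Omega_{O_x}+d\phi\wedge\Omega_{O_x}$. By Lemma 2.2(a),
$$\operatorname{dlog}\phi\wedge\beta\in N^j_{\mathfrak m_x}=\pi N^j_{\mathfrak m_x}\subset(\mathcal I\mathcal E^j)_B .$$
This proves the claim.

As a $V[t]$-module, $H^0(\mathcal R_x)$ is generated by the forms
$$a\operatorname{dlog}b_1(x)\cdots\operatorname{dlog}b_{j-1}(x),\qquad a\in\sqrt{\mathfrak aV_L},\quad 0\ne b_i\in K[t],\quad\deg b_i<\deg\phi.\tag{1}$$

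**Step 4: integral forms with prescribed residue.** Fix $a\in\sqrt{\mathfrak aV_L}$ and let $n=[L:K]$. The non-leading coefficients of the minimal polynomial of $a$ lie in $\mathfrak a$. Using companion blocks, choose a $K$-basis of $L$ in which multiplication by $a$ is a matrix over $V$ whose entries on and below the diagonal lie in $\mathfrak a$. Regard $a$ and $x$ as matrices in this basis, and put
$$u=t-x\in GL_n(E),\qquad\eta_a=\operatorname{Tr}(a\,u^{-1}du)\in\Omega^1_E,$$
where $d$ is applied entrywise.

Write $a=c(x)$ with $c\in K[t]$. Then $(a-c(t))u^{-1}$ is a polynomial matrix, and $\operatorname{Tr}(u^{-1}du)=\operatorname{dlog}\phi$. So $\eta_a-c(t)\operatorname{dlog}\phi$ is regular on $\mathbb A^1_K$. Thus $\eta_a$ has residue $a$ at $x$ and no other pole on $\mathbb A^1_K$.

We claim that $\eta_a\in\mathcal I_B\Omega_B^{1,+}$ for every $B\in\mathcal Y$. Because $a$ commutes with $u$, any factorization $u=g\delta h$ gives
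$$\eta_a=\operatorname{Tr}(g^{-1}a\,dg)+\operatorname{Tr}(hah^{-1}\,\delta^{-1}d\delta)+\operatorname{Tr}(ah^{-1}\,dh).\tag{2}$$

If $\mathcal I_B=B$, choose $g,h\in GL_n(B)$ and $\delta$ diagonal. Each term of (2) then lies in $\Omega_B^{1,+}$.

Otherwise $\mathcal I_B$ is a prime $\mathfrak Q$. Replacing $B$ by $B_{\mathfrak Q}$ does not change $\mathfrak Q\Omega_B^{1,+}$, so assume that $\mathfrak Q$ is maximal. We can then choose $\delta$ monomial and $g,h\in GL_n(B)$ upper triangular modulo $\mathfrak Q$. To obtain this Iwahori decomposition, take as pivot the leftmost entry of minimal valuation in the lowest row containing such an entry, clear its row and column, and repeat.

The matrices $g^{-1}a$, $hah^{-1}$ and $ah^{-1}$ have entries in $\mathfrak Q$ on and below the diagonal. The matrix $\delta^{-1}d\delta$ is diagonal with dlog entries. Each nonzero entry $y$ of $g$ or $h$ below the diagonal satisfies $dy=y\operatorname{dlog}y\in\mathfrak Q\Omega_B^{1,+}$. So every summand of the three traces lies in $\mathfrak Q\Omega_B^{1,+}$. This proves the claim.

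Now $\eta_a\wedge\operatorname{dlog}b_1(t)\cdots\operatorname{dlog}b_{j-1}(t)$ is a global section of $\mathcal I\mathcal G^j$. It has residue (1) at $x$, and its other residues lie at points of smaller degree. Induction on the degree, as in the Milnor–Tate computation of $K^M_*(K(t))$, shows that Res is surjective on global sections. With Step 2, this gives $H^1(\mathcal Y,\mathcal I\mathcal E^j)=0$.

**Step 5: global sections.** Clearly $P^j_{\mathfrak a}\subset H^0$. Conversely, restriction to $\mathbb A^1_K$ shows that a global section $\omega$ lies in $\Omega^j_K[t]\oplus\Omega^{j-1}_K[t]\wedge\theta$.

Every element of $E^\times$ is a constant times a ratio of primitive polynomials. So the stalk at the Gauss point is the localization of $P^j_{\mathfrak a}$ at the primitive polynomials. Hence $w\omega\in P^j_{\mathfrak a}$ for some primitive $w$, and McCoy's lemma gives $\omega\in P^j_{\mathfrak a}$. ∎

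We need one variant. Take $\mathfrak a=\mathfrak q$ and put $\mathcal M^j=\{\omega\in\mathcal E^j:f\omega\in\mathcal I\mathcal E^j\}$. By flatness of $\mathcal E^j$, its stalk is $\mathcal E^j_B$ if $f\in\mathcal I_B$, and $(\mathcal I\mathcal E^j)_B$ otherwise.

**Proposition 3.2.** $R\Gamma(\mathcal Y,\mathcal M^j)=P^j_{\mathfrak q}$.

*Proof.* We may assume $f=t$. We show that $\mathcal T=\mathcal M^j/\mathcal I\mathcal E^j$, which is killed by $t$, has no cohomology. By Proposition 3.1,
$$R\Gamma(\mathcal Y,\mathcal E^j/\mathcal I\mathcal E^j)=M[t],\qquad M=(\Omega_V^{j,+}\oplus\Omega_V^{j-1,+}\operatorname{dlog}t)/\mathfrak q .$$
Since $t$ is injective on $M[t]$, we get $H^0(\mathcal T)=0$. By Step 0, it remains to lift each $s\in H^0(\mathcal E^j/\mathcal M^j)$ to $M[t]$. Certainly $ts$ lifts to some $\omega\in M[t]$.

The Gauss ring of $V_{\mathfrak q}$ has residue field $\kappa(\mathfrak q)(t)$. Let $B$ be the preimage in it of the valuation ring
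$$\bar B=V/\mathfrak q+t\,\kappa(\mathfrak q)[t]_{(t)}.$$
The $B$-valuation of a polynomial is the minimum of the valuations of its monomials. It follows that $\mathcal E^j_B=B\otimes_V(\Omega_V^{j,+}\oplus\Omega_V^{j-1,+}\operatorname{dlog}t)$, and so $(\mathcal E^j/\mathcal M^j)_B=\bar B\otimes_V M$.

Apply the map $\bar B\to V/\mathfrak q$, $t\mapsto0$, to the equation $\omega=ts$. It shows that $\omega=t\omega'$ with $\omega'\in M[t]$. Since $t$ is injective on $\mathcal E^j/\mathcal M^j$, the element $\omega'$ lifts $s$. ∎

## 4. Proof of Theorem A

We use the following standard facts about the cdh topology over a variety; see [EHIK, §2].

- A presheaf of complexes that vanishes on the empty scheme is a sheaf if and only if it sends Nisnevich squares and abstract blow-up squares to cartesian squares. Sheaves are nil-invariant.
- Cohomological dimension is bounded by dimension.
- Sheaves extend by filtered colimits to all quasi-compact quasi-separated (qcqs) schemes, and retain descent for finitely presented squares.
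- Sheafification does not change values on henselian valuation rings. Those of finite rank detect equivalences of sheaves.

A *pair* $(S,U)$ is a qcqs $k$-scheme with a quasi-compact open subset. Morphisms of pairs carry the open subset into the open subset. For $S=\operatorname{Spec}R$, let $R^\flat$ be the image of $R$ in $\mathcal O(U)$, and define the prelog ring
$$P(S,U)=(R^\flat,\ R^\flat\cap\mathcal O(U)^\times).$$

Let $F$ be a functor from prelog $k$-algebras to complexes that commutes with filtered colimits and vanishes on the zero ring. Write $F_{\rm cdh}(S,U)$ for the value on $S$ of the cdh sheafification of $T\mapsto F(P(T,U_T))$, where $T$ runs over affine $S$-schemes. This is functorial in the pair.

Define $\underline\Omega^j=(\bigwedge^jL)_{\rm cdh}$. By Lemma 2.1, it is the cohomology of an ordinary cdh sheaf of $\mathcal O$-modules with stalks $\Omega^j(V,A)$.

**Lemma 4.1.** For every valuation ring $V$ and $A=V[1/g]$, we have $\underline\Omega^j(V,A)=\Omega^j(V,A)$. For every étale map $R\to R'$, we have $\underline\Omega^j(R,U)\otimes_RR'\simeq\underline\Omega^j(R',U_{R'})$.

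*Proof.* Let $V'$ be a henselian local ring of an étale $V$-algebra. It is a valuation ring, ind-étale over a localization of $V$ and with the same value group as that localization. Hence $\Omega^j(V',V'[1/g])=\Omega^j(V,A)\otimes_VV'$.

So on the small Nisnevich site of $V$, the sheaf $\underline\Omega^j$ is the quasi-coherent sheaf attached to $\Omega^j(V,A)$. This proves both assertions over valuation rings. In general, both sides of the second assertion define cdh sheaves on $R$-algebras, so this case suffices. ∎

**Proposition 4.2.** Let $f\in\{1,t\}$ and $\theta=dt/f$. For every pair, the map
$$\underline\Omega^j(S,U)[t]\oplus\underline\Omega^{j-1}(S,U)[t]\,\theta\longrightarrow\underline\Omega^j(S\times\mathbb A^1,\ U\times\{f\neq0\})$$
is an equivalence.

*Proof.* Both sides are cdh sheaves in $S$. So we may take $S=\operatorname{Spec}V$ with $V$ henselian of finite rank, and $U=\operatorname{Spec}V[1/g]$ with $g\ne0$. We induct on the rank. In rank $0$, the local rings of $\mathbb A^1_V$ are valuation rings, and Lemma 4.1 applies.

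In positive rank, use the notation of §3 with $\mathcal I=\sqrt{\pi\mathcal O}$. For $T$ over $Y=\mathbb A^1_V$, with its induced open subset, let
$$\Phi(T)=\operatorname{fib}\big(\underline\Omega^j(T)\to\underline\Omega^j(T/\pi)\big).$$
By cdh descent, $\Phi$ is invariant under blow-ups centred in $\pi=0$. It therefore defines a sheaf on $\mathcal Y$ whose derived global sections are $\Phi(Y)$. By Lemma 4.1 and nil-invariance, its stalk at $B$ is the kernel of the surjection
$$\Omega^j(B,B[1/gf])\to\Omega^j\big(B/\mathcal I_B,\ (B/\mathcal I_B)[1/gf]\big).$$

If $g\in\mathfrak q$, then $\Phi=\mathcal E^j$ and $\underline\Omega^j(Y/\pi)=0$. Proposition 3.1 with $\mathfrak a=V$ gives the result.

Suppose that $g\notin\mathfrak q$. Then every power of $g$ divides $\pi$. There are two cases for a stalk.

- If $f\in\mathcal I_B$, the target is zero and $B[1/gf]=B[1/\pi f]$. The stalk is $\mathcal E^j_B$.
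- If $f\notin\mathcal I_B$, then $\mathcal I_B$ is a prime not containing $gf$, and $f$ divides $\pi$. By Lemma 2.2, the stalk is $(\mathcal I\mathcal E^j)_B$.

Thus $\Phi=\mathcal M^j$, and $\Phi(Y)=P^j_{\mathfrak q}$ by Proposition 3.2. By Lemma 2.2, this same submodule of $\Omega^j_E$ is the kernel of the map induced by $V\to V/\mathfrak q$ on the left side of the proposition. The inductive hypothesis for $V/\mathfrak q$ concludes the proof. ∎

*Proof of Theorem A.* Starting from a point, Proposition 4.2 proves the first assertion for $(\mathbb A^d,\mathbb G_m^r\times\mathbb A^{d-r})$. Every nc pair is locally étale over such a pair, so Lemma 4.1 proves it in general.

On polynomial algebras, the Cartier sequences and the standard filtration of the de Rham–Witt complex [Il, I.3] build $W_n\Omega^j$ from the functors $\Omega^i$ by finitely many functorial cones and fibres. So the left Kan extension $LW_n\Omega^j$ has the same Zariski and cdh cohomology on smooth varieties. It agrees with $W_n\Omega^j$ on smooth algebras and on valuation rings [KM, §2]. This gives the second assertion. ∎

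The next corollary extends Hübner's comparison to all cohomological degrees. It is not used later.

**Corollary 4.3.** Let $(S,U)$ be an nc pair and let $\mathfrak S$ be the limit of the blow-ups of $S$ centred in $D$. Let $\Omega^{j,+}$ be the sheaf on $\mathfrak S$ of forms on $U$ whose value at each $y\in U$ lies in $\Omega_V^{j,+}$, for every valuation ring $V$ of $\kappa(y)$ centred on the given open set. Then $R\Gamma(\mathfrak S,\Omega^{j,+})\simeq R\Gamma(S,\Omega^j(\log D))$.

*Proof.* The functor $\underline\Omega^j$ is invariant under these blow-ups, so it defines a sheaf on $\mathfrak S$. By [Te2], a local ring $A^+$ of $\mathfrak S$ is the preimage in some $(A,\mathfrak m)=\mathcal O_{U,y}$ of a valuation ring $V\subset\kappa(y)$. Here $A=A^+[1/g]$, where $g$ is an equation of $D$.

For $T$ over $A^+$, compare the maps $\underline\Omega^j(T,U_T)\to\underline\Omega^j(U_T,U_T)$ for $T$ and for $T/\mathfrak m$. The resulting square is cartesian. It suffices to check this on a valuation ring $B$ with $g\ne0$. Since $g\mathfrak m=\mathfrak m$, either $g$ is a unit, or $\sqrt{\mathfrak mB}$ is a prime not containing $g$ and Lemma 2.2(a) applies.

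By Theorem A, the stalk at $A^+$ is therefore $\Omega^j_A\times_{\Omega^j_{\kappa(y)}}\Omega_V^{j,+}$. This is the stalk of $\Omega^{j,+}$. Now apply Theorem A to global sections. ∎

**Lemma 4.4.** For a variety $S$, we have $\underline\Omega^j(S,U)=0$ if $j>\dim S$.

*Proof.* Induct on the dimension. Closed covers reduce to integral $S$, and then the value is invariant under all modifications. It is therefore the cohomology of a sheaf on the Riemann–Zariski space of $k(S)$ over $S$. The stalks of this sheaf lie in $\Omega^j_{k(S)}=0$. ∎

## 5. The theory and its comparison theorems

Let $C$ be derived log crystalline cohomology: the left Kan extension of $R\Gamma_{\rm crys}(-/W)$ from finitely generated free prelog $k$-algebras [Bh1]. The reduction $C/p$ has an exhaustive, increasing, multiplicative *conjugate filtration*. Its graded pieces are the Frobenius twists of $\bigwedge^jL[-j]$. Put
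$$R\Gamma(S,U)=R\varprojlim_n\,(C/p^n)_{\rm cdh}(S,U).$$
By Lemmas 2.1 and 2.3, the natural map $C/p\to\Omega^\bullet$ is an equivalence on valuation pairs. Hence
$$R\Gamma(S,U)/p\ \text{ is the cdh hypercohomology of the complex of sheaves }\ \underline\Omega^\bullet.\tag{3}$$

### Independence of the compactification

We have $R\Gamma(S,\emptyset)=0$. Closed covers therefore allow us to replace $S$ by the closure of $U$, and they show additivity for disjoint unions of open subsets.

Suppose $(S',U')\to(S,U)$ is proper and $U'\cong U$. After taking closures, $U'$ is the full preimage of $U$. An abstract blow-up square then gives $R\Gamma(S,U)\simeq R\Gamma(S',U')$.

Define $R\Gamma(X/W)$ as the colimit of $R\Gamma(S,U)$ over all proper pairs equipped with a map $X\to U$. This is a functor of $X$. The index category is cofiltered, and compactifications of $X$ are coinitial, by Nagata's theorem and closure of graphs. So $R\Gamma(X/W)=R\Gamma(S,X)$ for any compactification $S$.

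### Proof of B(2)

For an affine open $T$ of an nc pair, there are natural maps
$$R\Gamma_{\rm crys}((T,D)/W_n)\longleftarrow C(P(T,U_T))/p^n\longrightarrow(C/p^n)_{\rm cdh}(T,U_T).$$
For $T$ in a basis of the topology, the monoid is $\mathcal O(T)^\times\times\mathbb N^r$ and $L=\Omega^1_T(\log D)$. Reduce to $n=1$ and use the conjugate filtration. The left map is then an equivalence by the log Cartier isomorphism, and the right map by Theorem A. Sheafify on $S$ and take the limit over $n$. ∎

### Proof of B(1)

An abstract blow-up square over $X$ extends to one over a compactification $S$. This gives descent for such squares.

Consider a Nisnevich square given by an open subset $X_1\subset X$ and an étale map $X'\to X$. Extend the latter to a proper map $S'\to S$ of compactifications. After base change to $S$-schemes $T$, the four corners define cdh sheaves. Working modulo $p^n$, it suffices to check that the square is cartesian when $T$ is the spectrum of a henselian valuation ring.

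Then $X_T$ is empty or henselian local. If $X_{1,T}=X_T$, there is nothing to prove. Otherwise $X'_T=X_T\sqcup X''$ with $X''$ lying over $X_{1,T}$, and additivity shows that the square is cartesian. This proves cdh descent.

Let $(S',U')$ be an nc pair. Proposition 4.2, Lemma 4.1 and Zariski descent give a Künneth formula for $\underline\Omega^*$ of its product with any pair. For proper $S'$, the conjugate filtration and $p$-completeness then give
$$R\Gamma(X/W)\otimes^L_WR\Gamma_{\rm crys}((S',D')/W)\simeq R\Gamma(X\times U'/W).\tag{4}$$
Taking $(\mathbb P^1,\mathbb A^1)$ gives $\mathbb A^1$-invariance.

The bound on degrees follows from (3), Lemma 4.4, the bound on cohomological dimension, and derived Nakayama. ∎

**Lemma 5.1.** Frobenius is invertible on $R\Gamma(X/W)[1/p]$.

*Proof.* On free prelog algebras, $C$ is computed by the log de Rham–Witt complex $M^\bullet$ [HyK], and Frobenius acts on $M^i$ by $\varphi=p^iF$. The Nygaard subcomplex $\mathcal N^r$ has terms $p^{r-i-1}VM^i$ for $i<r$, and $M^i$ for $i\ge r$. Here $V$ denotes Verschiebung. As for any saturated Dieudonné complex [BLM, §8]:

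- $C/\mathcal N^r$ is a finite extension of complexes of $k$-modules;
- the cone of $p:\mathcal N^r\to\mathcal N^{r+1}$ is $\Omega^{\ge r+1}$;
- the maps $\varphi/p^r$ identify $\operatorname{colim}_r(\mathcal N^r,p)$ with $C$.

Left Kan extend these statements and sheafify. By Lemmas 2.1 and 2.3, the cone in the second statement becomes the complex of sheaves $\underline\Omega^{\ge r+1}$. By Lemma 4.4, it has no hypercohomology on a compactification of $X$ when $r\ge d=\dim X$.

Thus $\varphi/p^d:\mathcal N^d\to C$ induces an equivalence on $p$-completed cdh cohomology. By the first statement, the inclusion $\mathcal N^d\to C$ does so after inverting $p$. ∎

### Proof of B(3)

Put $\mathsf E(X)=R\Gamma(X/W)[1/p]$. It is a cdh sheaf with cohomology in nonnegative degrees. Let $\mathsf E^h$ be its hypersheafification for the h-topology. We show that $\mathsf E=\mathsf E^h$.

On smooth varieties, $\mathsf E$ is an $\mathbb A^1$-invariant Nisnevich sheaf. By (4) for $\mathbb P^1$, the sequence $(\mathsf E[2n])_n$ is a rational $\mathbb P^1$-spectrum representing $\mathsf E$. Since $-1$ is a sum of squares in $k$, every such spectrum is a Beilinson motive, and Beilinson motives satisfy descent for h-hypercovers [CD, 16.2.14 and 14.3.4]. Hypercovers by smooth varieties are cofinal [dJ]. So $\mathsf E=\mathsf E^h$ on smooth varieties.

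The cone $Q$ of $\mathsf E\to\mathsf E^h$ is therefore a cdh sheaf that vanishes on smooth varieties. It inverts relative Frobenius, by Lemma 5.1 and because h-sheaves invert universal homeomorphisms. Extend $Q$ by filtered colimits. For a valuation ring $V$ we obtain $Q(V)=Q(V_{\rm perf})$.

By Temkin's inseparable local uniformization [Te3], $V_{\rm perf}$ is a filtered colimit of smooth $k$-algebras. So all stalks of $Q$ vanish, and $Q=0$.

Finally, choose a split proper hypercover $U_\bullet\to X$ with a simplicial normal crossing compactification $(S_\bullet,D_\bullet)$. By h-descent and B(2),
$$\mathsf E(X)\simeq R\Gamma_{\rm crys}((S_\bullet,D_\bullet)/W)[1/p].$$
Nakkajima's theorem [Na, §11] identifies the right side with $R\Gamma_{\rm rig}(X)$, functorially and independently of the hypercover. ∎

## 6. Finiteness

### Proof of B(4)

The module $H=H^i(X/W)$ is derived $p$-complete, and $H[1/p]$ is finite-dimensional by B(3). Choose a map $W^r\to H$ that is an isomorphism after inverting $p$. Its cokernel is derived $p$-complete and $p$-power torsion. Every such module is killed by a single power $p^N$ [Bh2].

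So the torsion of $H$ is killed by $p^N$, and $H/\text{torsion}$ embeds in $p^{-N}W^r$. This quotient is finite free, so it splits off. ∎

### Proof of B(5)

By B(4), $H^i(X/W)$ is finitely generated as soon as its $p$-torsion is finite-dimensional. That $p$-torsion is a quotient of $H^{i-1}(R\Gamma(X/W)/p)$. By (3), it suffices to show that $H^a(\underline\Omega^j(S,X))$ is finite-dimensional for $a+j=i-1$.

Let $\mathcal H^{a,j}_S$ be the Zariski cohomology sheaves of $\underline\Omega^j$ on a pair of varieties $(S,U)$. They are quasi-coherent by Lemma 4.1.

**Degrees $i\le2$.** By de Jong's generically étale alterations and Noetherian induction, there is a proper map $g:S'\to S$ such that $(S',g^{-1}U)$ is an nc pair and every point of $U$ has a preimage with finite separable residue extension.

Since $\Omega^j(V,A)\subset\Omega^j_K$, a section of $\mathcal H^{0,j}_S$ is determined by its values in $\Omega^j_{\kappa(y)}$ for $y\in U$. Hence $\mathcal H^{0,j}_S$ embeds in $g_*\Omega^j_{S'}(\log D')$, and is coherent for every pair.

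It remains to treat $H^1$ of the cdh sheaf $\mathcal O=\underline\Omega^0$ for proper $S$. Let $g_2:S'\times_SS'\to S$ be the projection. We claim that
$$0\to\mathcal O\to g_*\mathcal O\xrightarrow{p_1^*-p_2^*}g_{2*}\mathcal O$$
is exact.

Take a henselian valuation ring $V$ over $S$ with $U_V\ne\emptyset$, and a section $s$ on $S'_V$ whose two pullbacks agree. By the choice of $g$, the scheme $S'_V$ has a $V_L$-point for some finite Galois extension $L/K$. The value $c$ of $s$ there is Galois invariant, so $c\in V$. Since $\operatorname{Spec}V_L\to\operatorname{Spec}V$ is surjective, equality of the two pullbacks forces $s-c$ to vanish at every point over $U$. Thus $s=c$. The same $V_L$-point gives injectivity of the first map.

It follows that $H^0(g_*\mathcal O/\mathcal O)\subset H^0(g_{2*}\mathcal O)$ is finite-dimensional. So is $H^1(g_*\mathcal O)\subset H^1(S',\mathcal O_{S'})$, by Theorem A. Hence $H^1(\mathcal O)$ is finite-dimensional.

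**All degrees under local uniformization.** The hypothesis in dimension $\le d$ is the following. For $S$ integral of dimension $\le d$, $U\subset S$ dense open, and $V$ a valuation ring of $k(S)$ centred on $S$, the map $\operatorname{Spec}V\to S$ factors through a variety $T$ for which $(T,U_T)$ is an nc pair. It holds for $d\le3$ by Cossart–Piltant [CP].

We show that $\mathcal H_S^{a,j}$ is coherent, by induction on $\dim S$ and then on $a$. We may assume that $S$ is integral, $U$ is dense and $a\ge1$.

By quasi-compactness of the Riemann–Zariski space, there is a modification $g:S'\to S$ that locally on $S'$ factors through such nc pairs. By Theorem A, the map $\mathcal H^{a,j}_S\to g_*\mathcal H^{a,j}_{S'}$ is zero.

By blow-up descent and induction on the dimension, the map $\mathcal H^{a,j}_S\to R^ag_*\underline\Omega^j$ has coherent kernel. Its image lies in the kernel of the Leray edge map. That kernel is filtered by subquotients of $R^bg_*\mathcal H^{a-b,j}_{S'}$ with $b\ge1$, which are coherent by induction on $a$. So $\mathcal H^{a,j}_S$ is coherent. ∎

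### Proof of Theorem C

On valuation rings with trivial log structure, $C/p^n\to W_n\Omega^\bullet$ is an equivalence [KM, §2], [BLM, §9]. So for proper $X$ there are compatible natural maps
$$R\Gamma(X,W_n\Omega_X^\bullet)\to R\Gamma(X/W)/p^n$$
from classical de Rham–Witt cohomology. Let $G^i(X)$ be the image of the resulting map $H^i(X,W\Omega^\bullet_X)\to H^i(X/W)$. For smooth $X$ it is crystalline cohomology, by B(2). This gives (ii).

Choose $n$ such that $p^n$ kills the torsion of $H^i(X/W)$. That torsion then injects into $H^i(R\Gamma(X/W)/p^n)$. So the torsion of $G^i(X)$ is a subquotient of $H^i(X,W_n\Omega^\bullet_X)$. This module has finite length, because the sheaves $W_n\Omega^j_X$ are coherent on the proper $W_n$-scheme $W_nX$. With B(4), this gives (i).

For proper varieties, and for simplicial ones, there are natural maps
$$R\Gamma_{\rm rig}(X)\to R\Gamma_{\rm crys}(X/W)[1/p]\to R\Gamma(X,W\Omega_X^\bullet)[1/p]\to R\Gamma(X/W)[1/p];$$
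for the first two see [Be, §1] and [LZ, §3]. All three are equivalences for smooth $X$. The two ends satisfy descent for proper hypercovers, by [Ts] and the proof of B(3). Hence the composite is always an equivalence. Therefore $G^i(X)[1/p]=H^i(X/W)[1/p]$, which gives (iii). ∎

## References

- [AHI] T. Annala, M. Hoyois, R. Iwasa, *Atiyah duality for motivic spectra*, arXiv:2403.01561.
- [Be] P. Berthelot, *Finitude et pureté cohomologique en cohomologie rigide*, Invent. Math. 128 (1997).
- [Bh1] B. Bhatt, *p-adic derived de Rham cohomology*, arXiv:1204.6560.
- [Bh2] B. Bhatt, *Torsion completions are bounded*, J. Pure Appl. Algebra 223 (2019).
- [BLM] B. Bhatt, J. Lurie, A. Mathew, *Revisiting the de Rham–Witt complex*, Astérisque 424.
- [CD] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.
- [CP] V. Cossart, O. Piltant, *Resolution of singularities of threefolds in positive characteristic I, II*, J. Algebra 320 (2008), 321 (2009).
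- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [DLZ] C. Davis, A. Langer, T. Zink, *Overconvergent de Rham–Witt cohomology*, Ann. Sci. ÉNS 44 (2011).
- [EHIK] E. Elmanto, M. Hoyois, R. Iwasa, S. Kelly, *Cdh descent, cdarc descent, and Milnor excision*, Math. Ann. 379 (2021).
- [EM] E. Elmanto, M. Morrow, *Motivic cohomology of equicharacteristic schemes*, arXiv:2309.08463.
- [ES] V. Ertl, A. Shiho, *On infiniteness of integral overconvergent de Rham–Witt cohomology modulo torsion*, arXiv:1812.03720.
- [ESS] V. Ertl, A. Shiho, J. Sprang, *Integral p-adic cohomology theories for open and singular varieties*, arXiv:2105.11009.
- [Ge] T. Geisser, *Arithmetic cohomology over finite fields and special values of ζ-functions*, Duke Math. J. 133 (2006).
- [GR] O. Gabber, L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800.
- [HK] A. Huber, S. Kelly, *Differential forms in positive characteristic II*, arXiv:1706.05244.
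- [Hü] K. Hübner, *Logarithmic differentials on discretely ringed adic spaces*, arXiv:2009.14128.
- [HyK] O. Hyodo, K. Kato, *Semi-stable reduction and crystalline cohomology with logarithmic poles*, Astérisque 223.
- [Il] L. Illusie, *Complexe de de Rham–Witt et cohomologie cristalline*, Ann. Sci. ÉNS 12 (1979).
- [KM] S. Kelly, M. Morrow, *K-theory of valuation rings*, Compos. Math. 157 (2021).
- [KST] M. Kerz, F. Strunk, G. Tamme, *Towards Vorst's conjecture in positive characteristic*, Compos. Math. 157 (2021).
- [La] N. Lawless, *A comparison of overconvergent Witt de-Rham cohomology and rigid cohomology on smooth schemes*, arXiv:1810.10059.
- [LZ] A. Langer, T. Zink, *De Rham–Witt cohomology for a proper and smooth morphism*, J. Inst. Math. Jussieu 3 (2004).
- [Me] A. Merici, *A motivic integral p-adic cohomology*, arXiv:2211.14303.
- [MRS] A. Merici, K. Rülling, S. Saito, *A construction of tame sheaves and tame de Rham–Witt cohomology*, arXiv:2605.20858.
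- [Na] Y. Nakkajima, *Weight filtration and slope filtration on the rigid cohomology of a variety in characteristic p>0*, Mém. SMF 130–131 (2012).
- [Ol] M. Olsson, *The logarithmic cotangent complex*, Math. Ann. 333 (2005).
- [Pa] D. Park, *Poincaré duality in logarithmic motivic homotopy theory*, arXiv:2602.14574.
- [Te1] M. Temkin, *Stable modification of relative curves*, J. Algebraic Geom. 19 (2010).
- [Te2] M. Temkin, *Relative Riemann–Zariski spaces*, Israel J. Math. 185 (2011).
- [Te3] M. Temkin, *Inseparable local uniformization*, J. Algebra 373 (2013).
- [Ts] N. Tsuzuki, *Cohomological descent of rigid cohomology for proper coverings*, Invent. Math. 151 (2003).
- [vdP] M. van der Put, *Cohomology on affinoid spaces*, Compos. Math. 45 (1982).
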